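\documentclass[10pt,a4paper]{article}
\usepackage[margin=3.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Sp}{\mathbb S^1}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\SL}{\mathrm{SL}(2,\R)}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\title{Spectra of strange non-chaotic attractors: the Brjuno threshold}
\author{Claude}
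\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Strange non-chaotic attractors are widely held to have singular spectrum. We determine for which irrational circle rotations in the base this is true. If the frequency is not a Brjuno number, then every attractor with negative Lyapunov exponent of a $C^1$ forced map is rigid, and hence has singular spectrum. For every Brjuno frequency, there is a $C^\infty$ forced circle diffeomorphism whose strange non-chaotic attractor has a Lebesgue component. The same dichotomy holds for differential equations driven by two frequencies. We also show that the oriented Harper map at energy zero has a singular continuous component, and no absolutely continuous one, for every irrational frequency and every supercritical coupling.
\end{abstract}

\section{Introduction}
The power spectrum is one of the few features of a dynamical system that can be read off directly from an experiment. Quasiperiodic motion produces sharp peaks, while chaotic motion produces a broad band. Strange non-chaotic attractors (SNAs) \cite{GOPY} belong to neither class, and their spectra have been studied almost since their discovery \cite{BOA}.

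The accepted picture goes back to the numerical work of Pikovsky and Feudel \cite{PF}; see also \cite{PZFK,FPP}. According to it, the correlations on an SNA do not die out, and the continuous part of the spectrum is singular. This is listed among the characteristic properties of SNAs in the survey \cite[Section~II.C]{PNR}, and it is still used to tell them from chaotic attractors \cite{KJSP}. Since an attractor carried by a single graph has pure point spectrum, the general assertion to be examined is the following: \emph{an SNA over an irrational circle rotation has no absolutely continuous spectral component.}

The closest rigorous result concerns the original model $x\mapsto 2b\cos(2\pi\theta)\tanh x$ of \cite{GOPY}. Bezhaeva and Oseledets \cite{BO} showed that it has an SNA with a singular continuous component for every irrational frequency and large $b$. In this model, the attractor has two branches, which are interchanged exactly when $\cos 2\pi\theta<0$. One thus arrives at an explicit step cocycle, and the spectra of such cocycles have been studied in their own right \cite{Guenais}. This reduction depends on the collapse of the fibres over the zeros of the cosine. It is not available for invertible maps, and in particular not for differential equations. There, SNAs are known to exist \cite{Herman,Young,HaroPuig,Fuhrmann}, but the way in which their branches are permuted is a priori only measurable. To our knowledge, the spectral type has not been determined even for the Harper map of \cite{KS}, once the sign of the wave function is retained.

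We show that the above assertion is true if and only if the frequency violates the Brjuno condition (see Theorem~\ref{thm:main}). The reason is the following. To destroy the almost periodicity at a best return time $q_k$, the fibre maps must amplify a displacement of size about $1/q_{k+1}$ to size one. This takes about $\log q_{k+1}$ steps out of $q_k$. We prove that a negative Lyapunov exponent does not allow different scales to use the same steps, so that $\sum_k q_k^{-1}\log q_{k+1}$ has to be finite. The main work is to show that there is no further obstruction, even for $C^\infty$ circle diffeomorphisms. For the Harper map, on the other hand, we confirm the picture of Pikovsky and Feudel at every irrational frequency (see Theorem~\ref{thm:harper}).

The results are stated in Section~\ref{sec:main}. After some preparation in Section~\ref{sec:prereq}, we prove them in Sections~\ref{sec:singular} and~\ref{sec:lebesgue}. First, we fix the notation and collect the necessary background.

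\subsection{Setting and notation}
Let $\T=\R/\Z$. We write $\|t\|$ for the distance of $t\in\T$ to $0$ and $|B|$ for the Lebesgue measure of $B\subseteq\T$. Throughout, $\alpha$ is irrational and $\theta_n=\theta+n\alpha$. Replacing $\theta$ by $-\theta$ if necessary, we assume $0<\alpha<1/2$. The letter $C$ stands for constants which may change from line to line.

Let $1=q_0<q_1<\dots$ be the denominators of the convergents of $\alpha$ and put $\ell_j=\|q_{j-1}\alpha\|$. The sequence $(\ell_j)_{j\geq1}$ decreases, we have $q_{j+1}\geq q_j+q_{j-1}$, and
\begin{equation}\label{eq:cf}
\frac1{2q_j}<\ell_j<\frac1{q_j},\qquad q_j\ell_j+q_{j-1}\ell_{j+1}=1,\qquad \|m\alpha\|\geq\ell_j\quad(0<|m|<q_j).
\end{equation}
Any $q_j+q_{j-1}$ consecutive points of an orbit cut $\T$ into arcs of lengths $\ell_j$ and $\ell_{j+1}$. In particular, one of these points lies in $[0,\ell_j]$. As $q_{j+2}\geq2q_j$, we have $\sum_{q_j\geq Q}q_j^{-s}\leq4Q^{-s}$ and $\sum_{q_j\leq Q}q_j^{s}\leq4Q^{s}$ for $s\geq1$.

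\begin{defn}
We call $\alpha$ a \emph{Brjuno number} if $\sum_{j\geq0}q_j^{-1}\log q_{j+1}<\infty$.
\end{defn}
The Brjuno numbers have full measure and include all Diophantine numbers. Their complement is residual.

Let $X$ be a compact connected Riemannian manifold, possibly with boundary. A \emph{quasiperiodically forced (qpf) map} is a $C^1$ map
\[
f\colon\T\times X\to\T\times X,\qquad(\theta,x)\mapsto(\theta+\alpha,f_\theta(x)).
\]
We do not assume that $f$ is invertible. We write $f^n(\theta,x)=(\theta_n,f^n_\theta(x))$.

\subsection{Attractors and linear cocycles}\label{sec:cocycles}
An invariant probability measure $\mu$ of $f$ projects to Lebesgue measure on $\T$. Its conditional measures satisfy $(f_\theta)_*\mu_\theta=\mu_{\theta+\alpha}$. Its \emph{Lyapunov exponent} is
\[
\lambda(\mu)=\lim_{n\to\infty}\frac1n\int\log\|\partial_xf^n_\theta(x)\|\,d\mu\in[-\infty,\infty).
\]
\begin{defn}
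An \emph{attractor} is an ergodic measure $\mu$ with $\lambda(\mu)<0$. It is \emph{continuous} if there is a compact set $\Gamma\subseteq\T\times X$ which projects to $\T$ as a finite covering and whose fibre over $\theta$ equals $\operatorname{supp}\mu_\theta$ for almost every $\theta$. Otherwise, we call $\mu$ a \emph{strange non-chaotic attractor}.
\end{defn}
Every attractor is carried by a measurable graph with finitely many branches (see Lemma~\ref{lem:structure}). On a continuous attractor, $f$ is a lift of the rotation to a finite union of circles. It thus has pure point spectrum.

Our examples come from continuous maps $A\colon\T\to\SL$. Put $A_n(\theta)=A(\theta_{n-1})\cdots A(\theta)$ and $L(A)=\lim_n\frac1n\int\log\|A_n\|\,d\theta$. On the unit circle $\Sp\subseteq\R^2$, the cocycle $A$ induces
\[
f_A(\theta,x)=\big(\theta+\alpha,\;A(\theta)x/|A(\theta)x|\big).
\]
For $V\colon\T\to\R$, the corresponding \emph{Schr\"odinger cocycle} is
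\[
A^V(\theta)=\begin{pmatrix}V(\theta)&-1\\1&0\end{pmatrix}.
\]

Suppose $L(A)>0$. By Oseledets' theorem, there are measurable unit vectors $u(\theta)$ and $s(\theta)$ spanning the unstable and the stable direction. The \emph{orientation cocycle} $\sigma\colon\T\to\{\pm1\}$ is given by
\[
A(\theta)u(\theta)=\sigma(\theta)\,|A(\theta)u(\theta)|\,u(\theta+\alpha).
\]
It depends on the choice of the sign of $u$. We put $\sigma^{(n)}(\theta)=\prod_{k=0}^{n-1}\sigma(\theta_k)$, and use the same notation for other $\pm1$-valued functions.

The measure $\mu_A$ with conditional measures $\frac12(\delta_{u(\theta)}+\delta_{-u(\theta)})$ is $f_A$-invariant and has $\lambda(\mu_A)=-2L(A)$. For almost every $\theta$, the orbit of each $x\neq\pm s(\theta)$ is asymptotic to that of $u(\theta)$ or of $-u(\theta)$. Hence, if $\mu_A$ is ergodic, then Lebesgue almost every orbit of $f_A$ is equidistributed with respect to $\mu_A$.

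\subsection{Basic notions from spectral theory}
Let $U$ be a unitary operator. The \emph{spectral measure} of a vector $h$ is the measure on $\T$ with Fourier coefficients $\langle U^nh,h\rangle$. The Hilbert space is the orthogonal sum of the three invariant subspaces on which the spectral measures are pure point, singular continuous, and absolutely continuous. The spectrum is \emph{singular} if the third subspace is trivial. It is \emph{Lebesgue} if the maximal spectral type is that of Lebesgue measure.

The spectrum of $\mu$ is that of the operator $Uh=h\circ f$ on $L^2(\mu)$. For continuous $h$, the spectral measure is the power spectrum of the signal $h(f^nz)$ along any orbit equidistributed with respect to $\mu$. We call $\mu$ \emph{rigid} if $f^{n_k}$ converges to the identity in measure for some $n_k\to\infty$. In this case $\langle U^{n_k}h,h\rangle\to\|h\|^2$ for all $h$. By the Riemann--Lebesgue lemma, the spectrum is then singular.

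The space $L^2(\mu_A)$ splits into the functions which are even and those which are odd under $x\mapsto-x$. On the even functions, $U$ acts as the rotation. On the odd ones, it is unitarily equivalent to
\[
U_\sigma\colon L^2(\T)\to L^2(\T),\qquad U_\sigma h(\theta)=\sigma(\theta)h(\theta+\alpha).
\]
In particular, \emph{if $U_\sigma$ has no eigenvectors, then $\mu_A$ is ergodic and is an SNA}. We recall Helson's purity law together with its short proof.

\begin{lem}[{cf. \cite{Helson}}]\label{lem:purity}
For measurable $\sigma\colon\T\to\{\pm1\}$, the spectrum of $U_\sigma$ is either pure point, or purely singular continuous, or Lebesgue.
\end{lem}
\begin{proof}
Multiplication by $e^{2\pi i\theta}$ conjugates $U_\sigma$ to $e^{2\pi i\alpha}U_\sigma$. It therefore maps each of the three subspaces onto itself. By Wiener's theorem, each of them has the form $L^2(B)$. Invariance under $U_\sigma$ makes $B$ rotation invariant, so that $|B|\in\{0,1\}$. Moreover, the maximal spectral type is quasi-invariant under the rotation by $\alpha$. If it is absolutely continuous, it is hence equivalent to Lebesgue measure.
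\end{proof}

\section{Main results}\label{sec:main}
Our principal result is the following dichotomy.

\begin{thm}\label{thm:main}
Let $\alpha$ be irrational.
\begin{enumerate}[(i)]
\item If $\alpha$ is not a Brjuno number, then every attractor of every qpf map with frequency $\alpha$ is rigid. In particular, its spectrum is singular.
\item If $\alpha$ is a Brjuno number, then there is $V\in C^\infty(\T,\R)$ such that, for $A=A^V$, we have $L(A)>0$ and $\mu_A$ is an SNA with Lebesgue spectrum on the odd functions.
\end{enumerate}
\end{thm}

Part (i) needs neither invertibility nor a restriction on the dimension of $X$. In part (ii), $f_A$ is a $C^\infty$ diffeomorphism of the two-torus which is homotopic to the identity. Along almost every orbit, the first coordinate of $x$ is a signal whose autocorrelation tends to zero and whose power spectrum has a density. Part (ii) applies to the golden mean, which is the usual choice in numerical studies.

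The dichotomy carries over to continuous time, where attractors, SNAs and spectra are defined in the same way (see Section~\ref{sec:poincare}).

\begin{cor}\label{cor:flows}
Let $X$ be closed, let $\rho=(\alpha,1)$, and consider equations $\dot x=F(\vartheta+t\rho,x)$ with $\vartheta\in\T^2$ and $F$ of class $C^1$. If $\alpha$ is not a Brjuno number, then all of their attractors have singular spectrum. If $\alpha$ is a Brjuno number, then there are $a_1,a_2\in C^\infty(\T^2,\R)$ such that
\[
\dot x=a_1(\vartheta+t\rho)-a_2(\vartheta+t\rho)\sin^2x,\qquad x\in\R/2\pi\Z,
\]
has an SNA with absolutely continuous spectrum on the functions which change sign under $x\mapsto x+\pi$.
\end{cor}

We obtain Theorem~\ref{thm:main}(ii) from a general statement about which orientation cocycles occur. For a closed non-empty set $K\subseteq\T$, put
\[
\Delta_K(n)=\min\{\|c-c'-m\alpha\|\colon c,c'\in K,\ 0<|m|\leq n\}.
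\]
We say that $K$ is \emph{non-resonant} if $\Delta_K(n)>0$ for all $n$ and $\sum_nn^{-2}\log(1/\Delta_K(n))<\infty$. For a single point, this is the Brjuno condition.

\begin{thm}\label{thm:realisation}
Let $K$ be non-resonant and let $\varphi\colon\T\setminus K\to\{\pm1\}$ be locally constant. Then there is $V\in C^\infty(\T,\R)$ with $L(A^V)>0$ such that, for a suitable choice of the sign of $u$, the orientation cocycle of $A^V$ equals $\varphi$ almost everywhere.
\end{thm}

The proof is a multiscale construction in the tradition of Young \cite{Young}, who also works under the Brjuno condition. The idea of correcting the cocycle at each scale, so that the critical points do not move, is due to Wang and You \cite{WY1,WY2}. They use it for two critical points and frequencies of bounded type, whereas we need infinite critical sets and all Brjuno frequencies. We then choose $\varphi$ at random, as Helson and Parry \cite{HP} did in their construction of measurable two-point extensions with a Lebesgue component. Here, the difficulty is to reconcile the randomness with the non-resonance of $K$.

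Our last two results concern analytic cocycles. The \emph{oriented Harper map} at energy zero is the map $f_A$ with $A=A^V$ and $V(\theta)=2b\cos2\pi\theta$. Herman \cite{Herman} proved that $L(A)\geq\log b$ for every irrational $\alpha$.

\begin{thm}\label{thm:harper}
For every irrational $\alpha$ and every $b>1$, the measure $\mu_A$ of the oriented Harper map at energy zero is an SNA with purely singular continuous spectrum on the odd functions.
\end{thm}

This is the counterpart of the result of \cite{BO} for an analytic diffeomorphism. Finally, for almost every frequency, the potential in Theorem~\ref{thm:main}(ii) cannot be analytic.

\begin{prop}\label{prop:analytic}
Suppose $\sup_jq_{j+1}/q_j=\infty$. If $A\colon\T\to\SL$ is real-analytic and $L(A)>0$, then $\mu_A$ is rigid.
\end{prop}

\begin{rem}
We do not decide whether a real-analytic qpf map outside the scope of these statements can have an attractor with a Lebesgue component.
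\end{rem}

\section{Prerequisites}\label{sec:prereq}
We first describe the structure of attractors and then reduce Corollary~\ref{cor:flows} to Theorem~\ref{thm:main}.

\subsection{The structure of attractors}
Part (b) below is well known for diffeomorphisms \cite{LeJan,RW}. We include a proof which covers our setting.

\begin{lem}\label{lem:structure}
Let $\mu$ be an attractor of a qpf map $f$.
\begin{enumerate}[(a)]
\item There are $N\in\N$, $r>0$, a continuous function $\Psi$, and an ergodic measure $\nu$ of $T=f^N$ such that $\mu=\frac1N\sum_{k<N}f^k_*\nu$, $\int\Psi\,d\nu<0$, and
\begin{equation}\label{eq:lip}
\dist(T_\theta x,T_\theta y)\leq e^{\Psi(\theta,x)}\dist(x,y)\qquad\text{if }\dist(x,y)\leq r.
\end{equation}
\item There is $\kappa\in\N$ such that almost every $\mu_\theta$ is equidistributed on $\kappa$ points, which $f_\theta$ maps bijectively to those of $\mu_{\theta+\alpha}$. In particular, $f$ is invertible modulo $\mu$. The same holds for $(T,\nu)$, possibly with another $\kappa$.
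\end{enumerate}
\end{lem}
\begin{proof}
(a) Choose $N$, and then $\eta>0$, such that $\Psi=\log(\|\partial_xf^N_\theta(x)\|+\eta)$ has negative $\mu$-integral. Uniform continuity of the derivative yields $r$. The measure $\mu$ has finitely many ergodic components under $f^N$, which $f$ permutes cyclically. Let $\nu$ be one on which $\Psi$ has negative integral.

(b) Write $z=(\theta,x)$ and $S_n\Psi=\sum_{k<n}\Psi\circ T^k$. For $\nu$-almost every $z$, we have $S_n\Psi(z)\to-\infty$. Let $B_z$ be the ball around $x$ of radius $r\exp(-\sup_{n\geq0}S_n\Psi(z))$. By \eqref{eq:lip}, the diameter of $T^n_\theta(B_z)$ tends to $0$. Further, $\nu_\theta(B_z)>0$ almost surely.

Put $m_\eps(z)=\nu_\theta(B(x,\eps))$. We get $\liminf_nm_\eps(T^nz)\geq\nu_\theta(B_z)$. Invariance and Fatou's lemma give $\int m_\eps\,d\nu\geq\int\nu_\theta(B_z)\,d\nu>0$. Letting $\eps\to0$, we see that $\nu_\theta$ has atoms for a set of $\theta$ of positive measure. Since $\nu\leq N\mu$, the same is true of $\mu_\theta$.

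The function $m(z)=\mu_\theta(\{x\})$ satisfies $m\circ f\geq m$. It is therefore almost surely constant, and the constant is positive. This proves the assertion for $\mu$, and the same argument applies to $\nu$.
\end{proof}

\subsection{Flows and their Poincar\'e maps}\label{sec:poincare}
We pass between flows and maps in the usual way; compare \cite[Section~3.2]{Fuhrmann}. Let $\Xi_t$ be the flow on $\T^2\times X$ generated by $\dot\vartheta=\rho$, $\dot x=F(\vartheta,x)$. The restriction of $\Xi_1$ to $\{\vartheta_2=0\}$ is a qpf map $f$ with frequency $\alpha$. The ergodic measures of the flow are the measures $\int_0^1(\Xi_t)_*\mu\,dt$ with $\mu$ ergodic for $f$. This correspondence preserves the Lyapunov exponent as well as the continuity of attractors.

\begin{proof}[Proof of Corollary~\ref{cor:flows}, assuming Theorem~\ref{thm:main}]
The map $(z,t)\mapsto\Xi_t(z)$, $t\in[0,1)$, conjugates $f\times\mathrm{id}$ to $\Xi_1$. Hence, rigidity passes from $f$ to the flow, which proves the first assertion.

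For the second one, take $V$ from Theorem~\ref{thm:main}(ii). Choose smooth functions $\beta_1$ and $\beta_2$ of integral one with compact supports in $(0,\frac12)$ and $(\frac12,1)$, respectively. For $\vartheta_2\in[0,1)$, put
\[
a_1(\vartheta)=\tfrac\pi2\beta_1(\vartheta_2),\qquad a_2(\vartheta)=\beta_2(\vartheta_2)V(\vartheta_1-\vartheta_2\alpha).
\]
The equation in the statement is the one for the polar angle of the solutions of
\[
\dot Y=\left[a_1\begin{pmatrix}0&-1\\1&0\end{pmatrix}+a_2\begin{pmatrix}0&1\\0&0\end{pmatrix}\right]Y.
\]
Over $\vartheta=(\theta,0)$, the time-one map of this system is $A^V(\theta)$. Thus, $\Xi_1$ acts on the odd functions as $U_\sigma\otimes\mathrm{Id}$, which has absolutely continuous spectrum. Finally, a measure on $\R$ whose projection to $\R/\Z$ is absolutely continuous is itself absolutely continuous.
\end{proof}

\section{Attractors with singular spectrum}\label{sec:singular}
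In this section, we repeatedly use that every measurable function $\xi$ on $\T$ satisfies $\xi(\cdot+t)\to\xi$ in measure as $t\to0$.

\subsection{Rigidity at non-Brjuno frequencies}
The next lemma limits how often a Birkhoff sum with negative drift can climb by prescribed amounts.

\begin{lem}\label{lem:ascent}
Let $T$ be an invertible ergodic transformation of a probability space with measure $\nu$, and let $\Psi$ be bounded with $\int\Psi\,d\nu<0$. Put $W=\sup_{m\geq0}\sum_{j=1}^m\Psi\circ T^{-j}$. Suppose $n_k\in\N$, $D_{k+1}\geq2D_k>0$, and $\sum_kD_k/n_k=\infty$. Then
\[
\liminf_{k\to\infty}\ \nu\Big\{\max_{0\leq n\leq n_k}W\circ T^n\geq D_k\Big\}=0.
\]
\end{lem}
\begin{proof}
The function $W$ is almost surely finite and satisfies $W\circ T=\max\{W+\Psi,0\}$. Hence, the function $p(D)=\nu\{W<D\leq W\circ T\}$ is integrable:
\[
\int_0^\infty p(D)\,dD=\int(W\circ T-W)^+\,d\nu\leq\sup|\Psi|.
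\]
Let $D\in[D_k/2,D_k]$. A sequence which reaches $D_k$ either starts at a height of at least $D_k/2$ or crosses the level $D$ upwards. The measure in the statement is therefore at most
\[
\nu\{W\geq D_k/2\}+n_kp(D).
\]
The first term tends to $0$. If the assertion were false, there would thus be $c>0$ with $p\geq c/n_k$ on $[D_k/2,D_k]$ for all large $k$. These intervals have disjoint interiors, so $p$ would not be integrable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Take $T=f^N$, $\nu$, $\Psi$ and $r$ from Lemma~\ref{lem:structure}. It suffices to show that $\nu$ is rigid for $T$. Indeed, $f$ is uniformly continuous and commutes with $T$, so that all the measures $f^k_*\nu$ are then rigid along the same sequence. Let $\xi_1(\theta),\dots,\xi_\kappa(\theta)$ be a measurable enumeration of the atoms of $\nu_\theta$.

Let $\mathcal K=\{k\colon q_{k+1}\geq q_k^4\}$. Since $\sum_kq_k^{-1}\log q_k<\infty$, the Brjuno series still diverges when restricted to $\mathcal K$. For $k<k'$ in $\mathcal K$, we have $q_{k'+1}\geq q_{k+1}^4$. We may hence apply Lemma~\ref{lem:ascent} along $\mathcal K$ with $n_k=q_k$ and $D_k=\frac12\log q_{k+1}$. This gives a sequence of $k\in\mathcal K$ along which, outside a set of $\nu$-measure $o(1)$,
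\begin{equation}\label{eq:W}
e^{W(T^nz)}\leq q_{k+1}^{1/2}\qquad(0\leq n\leq q_k).
\end{equation}
All limits below are taken along this sequence. Put $q=q_k$ and $t=Nq\alpha$, so that $\|t\|\leq N/q_{k+1}$.

Fix $i$, let $z=(\theta,\xi_i(\theta))$, and set
\[
d_n=\dist\big(T^n_\theta(\xi_i(\theta)),\,T^n_{\theta+t}(\xi_i(\theta+t))\big).
\]
If $d_n\leq r$, then $d_{n+1}\leq e^{\Psi(T^nz)}d_n+C\|t\|$. Suppose that \eqref{eq:W} holds, that $n\leq q$, and that $d_0,\dots,d_{n-1}\leq r$. Then
\[
d_n\leq e^{S_n\Psi(z)}d_0+C\|t\|\,n\,e^{W(T^nz)}\leq e^{\sup_mS_m\Psi(z)}d_0+CNq_{k+1}^{-1/4}.
\]
The right-hand side does not depend on $n$ and tends to $0$ in measure. By induction, it bounds $d_q$ whenever it is at most $r$. Thus, $d_q\to0$ in measure.

Define permutations $\pi(\theta)$ of $\{1,\dots,\kappa\}$ by $T^q_\theta(\xi_i(\theta))=\xi_{\pi(\theta)i}(\theta+t)$. We have just shown that
\[
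\dist\big(\xi_{\pi(\theta)i}(\theta+t),\ \xi_{\pi(\theta+t)i}(\theta+2t)\big)\to0\quad\text{in measure}.
\]
Moreover, $\max_j\dist(\xi_j(\theta+2t),\xi_j(\theta+t))\to0$ in measure. The minimal distance between two branches over $\theta+t$ is positive, and its distribution does not depend on $t$. It follows that $\pi(\theta+t)=\pi(\theta)$ outside a set of measure $o(1)$.

Consequently, outside a set of measure $o(1)$, we have $\pi(\theta+jt)=\pi(\theta)$ for all $0\leq j<\kappa!$. As $\pi(\theta)^{\kappa!}$ is the identity, this gives
\[
T^{\kappa!q}(\theta,\xi_i(\theta))=(\theta+\kappa!t,\ \xi_i(\theta+\kappa!t)).
\]
Hence, $T^{\kappa!q}$ converges to the identity in measure.
\end{proof}

\subsection{Analytic cocycles and the Harper map}
Although $\sigma$ is only measurable, its long products can be compared with signs of matrix coefficients.

\begin{lem}\label{lem:count}
Let $A\colon\T\to\SL$ be continuous with $L(A)>0$. There are unit vectors $e,e'$ such that $P_n(\theta)=\langle A_n(\theta)e,e'\rangle$ satisfies $|P_n|\to\infty$ in measure and such that, with $Z_n$ the number of zeros of $P_n$,
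\[
\big|\{\theta\colon\sigma^{(n)}(\theta+t)\neq\sigma^{(n)}(\theta)\}\big|\leq Z_n\|t\|+o(1)\qquad(n\to\infty,\ t\to0).
\]
\end{lem}
\begin{proof}
Write $e=c_u(\theta)u(\theta)+c_s(\theta)s(\theta)$ and $c'(\theta)=\langle u(\theta),e'\rangle$. Excluding countably many $e$ and $e'$, we achieve that $c_u\neq0$ and $c'\neq0$ almost everywhere. Now,
\[
P_n(\theta)=c_u(\theta)\,\sigma^{(n)}(\theta)\,|A_n(\theta)u(\theta)|\,c'(\theta_n)+c_s(\theta)\langle A_n(\theta)s(\theta),e'\rangle.
\]
The modulus of the first term tends to $\infty$ in measure, while the second term tends to $0$. Outside a set of measure $o(1)$, we thus have
\[
\sigma^{(n)}(\theta)=\sgn P_n(\theta)\,\sgn c_u(\theta)\,\sgn c'(\theta_n).
\]
Translation by $t$ changes the last two factors on a set of measure $o(1)$, uniformly in $n$. It changes the first factor only if a zero of $P_n$ lies between $\theta$ and $\theta+t$.
\end{proof}

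\begin{proof}[Proof of Proposition~\ref{prop:analytic}]
The function $P_n$ is holomorphic and bounded by $e^{Cn}$ on a fixed strip around the real axis. For large $n$, its modulus is at least $1$ at some real point. Jensen's formula gives $Z_n\leq Cn$.

Choose $j\to\infty$ with $q_j/q_{j+1}\to0$, and apply Lemma~\ref{lem:count} with $n=q_j$ and $t=q_j\alpha$. We find that $\sigma^{(2q_j)}(\theta)=\sigma^{(q_j)}(\theta)\sigma^{(q_j)}(\theta+t)$ tends to $1$ in measure. Hence, $\mu_A$ is rigid along $2q_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:harper}]
With $E=\operatorname{diag}(1,-1)$, we have $A(\theta+\frac12)=-EA(\theta)E$. We may therefore choose $u$ such that $u(\theta+\frac12)=Eu(\theta)$. Then
\begin{equation}\label{eq:sym}
\sigma(\theta+\tfrac12)=-\sigma(\theta).
\end{equation}
Suppose $h$ is an eigenfunction of $U_\sigma$. By ergodicity, $|h|$ is a non-zero constant. Due to \eqref{eq:sym}, the function $k=h(\cdot+\frac12)/h$ satisfies $k(\theta+\alpha)=-k(\theta)$. It is thus invariant under the rotation by $2\alpha$, hence constant, and hence zero. This is impossible, so $U_\sigma$ has no eigenvectors.

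By Hurwitz's theorem, there are infinitely many $n$ with $n\|2n\alpha\|<1/\sqrt5$. For these, write $n\alpha=p/2+t$ with $p\in\Z$ and $2n|t|<1/\sqrt5$. By \eqref{eq:sym},
\[
\sigma^{(2n)}(\theta)=(-1)^{np}\sigma^{(n)}(\theta)\sigma^{(n)}(\theta+t).
\]
For large $n$, the function $P_n$ is a non-zero trigonometric polynomial of degree at most $n$, so that $Z_n\leq2n$. Lemma~\ref{lem:count} yields
\[
|\langle U_\sigma^{2n}1,1\rangle|=\Big|\int\sigma^{(2n)}\,d\theta\Big|\geq1-\frac2{\sqrt5}-o(1).
\]
Since $2<\sqrt5$, the spectral measure of the constant function is not absolutely continuous. The theorem now follows from Lemma~\ref{lem:purity}.
\end{proof}

\section{Attractors with a Lebesgue component}\label{sec:lebesgue}
We first prove Theorem~\ref{thm:realisation}. Afterwards, we construct a set $K$ and a function $\varphi$ to which we apply it.

\subsection{Prescribing the orientation cocycle}
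Let $K$ and $\varphi$ be as in Theorem~\ref{thm:realisation}. We look for $V=v/\eps$, where $\eps$ is small and $v$ is a perturbation of a smooth function $g$ with sign $\varphi$. The entries of $A^V_n$ are, up to normalisation, determinants of tridiagonal matrices. We compute these by eliminating the sites in the order of decreasing distance to $K$. Each elimination shifts the remaining diagonal entries, and $v-g$ will cancel these shifts.

\paragraph{Choice of the scales.}
Put $R_j=4^j$. We call a non-negative sequence $(a_j)$ \emph{light} if $\sum_ja_j/R_j<\infty$. If $(a_j)$ is light, then so are $(a_{j+1})$ and $(\sum_{i\leq j}2^{j-i}a_i)$. Further, $(\omega_ja_j)$ is light for some non-decreasing sequence $1\leq\omega_j\to\infty$.

Let $d(\theta)=\dist(\theta,K)$. Put $\varrho_0=1$ and $\varrho_j=10^{-j}\Delta_K(R_j)$ for $j\geq1$. Then $\varrho_{j+1}\leq\varrho_j/10$. Since $K$ is non-resonant and $\Delta_K$ is non-increasing, $\log(1/\varrho_j)$ is light. By the definition of $\Delta_K$,
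\begin{equation}\label{eq:sep}
m\neq n,\quad d(\theta_m)<3\varrho_j,\quad d(\theta_n)<3\varrho_j\qquad\Longrightarrow\qquad|m-n|\geq R_j.
\end{equation}
The \emph{critical regions} $\cC_j=\{d<\varrho_j\}$ thus satisfy $|\cC_j|\leq1/R_j$. In particular, $|K|=0$. Note that $\cC_0=\T$.

Choose $1\leq\omega_j\to\infty$ such that $\log(1/\delta_j)$ is light, where $\delta_j=\varrho_{j+1}^{\omega_j}$. Take smooth functions $\beta_j\colon\T\to[0,1]$ which vanish near $K$, equal $1$ outside $\cC_{j+1}$, and whose $s$-th derivatives are bounded by $C_s\varrho_{j+1}^{-s}$. Then $g=\varphi\sum_{j\geq0}\delta_j\beta_j$, extended by $0$ on $K$, is $C^\infty$, and
\begin{equation}\label{eq:g}
\varphi g\geq\delta_j\qquad\text{outside }\cC_{j+1}.
\end{equation}
We write $\delta(\theta)=\delta_j$ for $\theta\in\cC_j\setminus\cC_{j+1}$.

Put $M_0=1$ and $M_{j+1}=9M_j^2/\delta_j$. Then $\log M_j$ is light, $\log M_j\geq j$, and
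\begin{equation}\label{eq:M}
\prod_{i<j}\frac2{\delta_i}\leq M_j,\qquad\prod_{i<j}M_i\leq M_j,\qquad\frac{M_j^2}{\varrho_{j+1}}\leq M_{j+1}.
\end{equation}
Next, choose a non-decreasing light sequence of positive integers $r_j$ with $r_j/\log M_{j+3}\to\infty$. Replacing finitely many initial terms by $1$, we may assume
\begin{equation}\label{eq:r}
\sum_j(r_j-1)/R_j\leq1/4.
\end{equation}
In particular, $r_0=1$ and $r_j\leq R_j$.

None of these choices involves $\eps$. We now set
\[
\gamma=\log\frac1\eps-\sum_{i\geq0}\frac{\log(2/\delta_i)}{R_i},\qquad\eta_j=M_{j+1}^3e^{-\gamma r_j},\qquad\eta_{-1}=0.
\]
Since $r_j^{-1}\log M_{j+3}$ is bounded, we can fix $\eps\leq1/2$ so small that $\gamma\geq1$ and $\eta_j\leq1/M_{j+3}$ for all $j$. This ensures
\begin{equation}\label{eq:eta}
8\eta_{j-1}+2\eta_j\leq\delta_j/2\qquad(j\geq0).
\end{equation}

\paragraph{Regular intervals and frames.}
For integers $a<b$, let $(a,b)=\{n\in\Z\colon a<n<b\}$. We call $b-a$ its \emph{length}. The interval $(a,b)$ is \emph{$j$-regular at $\theta$} if, for each $n\in(a,b)$,
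\begin{enumerate}[(R1)]
\item $\theta_n\notin\cC_j$;
\item if $\theta_n\in\cC_i$ for some $i<j$, then $n-a\geq r_i$ and $b-n\geq r_i$.
\end{enumerate}
The $0$-regular intervals are the empty ones. By \eqref{eq:sep}, \emph{the condition on $n-a$ in {\rm(R2)} holds automatically if $\theta_a\in\cC_{j-1}$}, and similarly for $b$.

A \emph{$j$-frame at $\theta$} is a pair $F$ of $j$-regular intervals $(a,0)$ and $(0,b)$, each of length at least $r_j$. Every $\theta\in\cC_j$ has a $j$-frame: take for $a$ and $b$ the times of the previous and the next visit to $\cC_j$.

We will construct smooth functions $v_0=g,v_1,v_2,\dots$ with $v_j=v_{j-1}$ outside $\cC_j$. For a $j$-regular interval $I=(a,b)$, let $H_I$ be the symmetric tridiagonal matrix with diagonal entries $v_{j-1}(\theta_n)$, $n\in I$, and off-diagonal entries $-\eps$. By (R1), we may replace $v_{j-1}$ by any later $v_i$ here. Whenever $H_I$ is invertible, we put
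\[
G_I=H_I^{-1},\qquad\tau(I)=\eps^{b-a}/|\det H_I|.
\]
For empty $I$, we set $\det H_I=1$ and $G_I=0$, so that $\tau(I)=\eps$. Otherwise, Cramer's rule gives $\tau(I)=\eps^2|G_I(a+1,b-1)|$. The \emph{shift} of a frame is
\[
\Sigma_F(\theta)=\eps^2G_{(a,0)}(-1,-1)+\eps^2G_{(0,b)}(1,1).
\]

\paragraph{The induction.}
We arrange that the following statements hold for all $j\geq0$.
\begin{itemize}
\item[$(\cH1)_j$] If $I$ is $j$-regular at $\theta$, then
\[
\det H_I\cdot\prod_{n\in I}\varphi(\theta_n)\geq\prod_{n\in I}\frac{\delta(\theta_n)}2\qquad\text{and}\qquad\|G_I\|\leq M_j.
\]
\item[$(\cH2)_j$] If $\theta\in\cC_j$ and $F$ is a $j$-frame at $\theta$, then $|v_j(\theta)-g(\theta)-\Sigma_F(\theta)|\leq8\eta_{j-1}$.
\item[$(\cH3)_j$] If $\theta\in\cC_{j+1}$ and $F$ is a $j$-frame at $\theta$, then $|v_j(\theta)-g(\theta)-\Sigma_F(\theta)|\leq2\eta_j$.
\end{itemize}
For $j=0$, all three are trivial.

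By \eqref{eq:sep}, the interval $(a,b)$ contains at most $1+(b-a)/R_i$ visits to $\cC_i$. Together with \eqref{eq:M}, the statement $(\cH1)_j$ therefore implies
\begin{equation}\label{eq:tau}
\tau(I)\leq\eps^{b-a}\prod_{i<j}(2/\delta_i)^{1+(b-a)/R_i}\leq M_je^{-\gamma(b-a)}
\end{equation}
for all $j$-regular $I=(a,b)$.

\begin{claim}\label{claim:schur}
The statements $(\cH1)_j$ and $(\cH2)_j$ imply $(\cH1)_{j+1}$.
\end{claim}
\begin{proof}
Let $I=(a,b)$ be $(j+1)$-regular and let $n_1<\dots<n_p$ be the times in $I$ at which $\theta_n\in\cC_j$. Put $n_0=a$ and $n_{p+1}=b$. The intervals $I_k=(n_k,n_{k+1})$ are $j$-regular. If $p=0$, we are done. Otherwise, each $I_k$ has length at least $r_j$, by (R2) and \eqref{eq:sep}.

Let $S$ be the Schur complement of $\bigoplus_kH_{I_k}$ in $H_I$. It is a symmetric tridiagonal $p\times p$ matrix. Its $k$-th diagonal entry is $v_j(\theta_{n_k})-\Sigma_F(\theta_{n_k})$, where $F$ is the $j$-frame at $\theta_{n_k}$ obtained by translating $I_{k-1}$ and $I_k$. Its off-diagonal entries have moduli $\tau(I_k)\leq\eta_j$. By $(\cH2)_j$ and \eqref{eq:eta},
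\[
\|S-\operatorname{diag}(g(\theta_{n_k}))\|\leq\delta_j/2.
\]
In view of \eqref{eq:g}, every matrix on the segment from $\operatorname{diag}(g(\theta_{n_k}))$ to $S$ has only eigenvalues of modulus at least $\delta_j/2$. Hence,
\[
\det S\cdot\prod_{k=1}^p\varphi(\theta_{n_k})\geq(\delta_j/2)^p\qquad\text{and}\qquad\|S^{-1}\|\leq2/\delta_j.
\]
Since $\det H_I=\det S\cdot\prod_k\det H_{I_k}$, the first assertion follows. The block which couples the sites $n_k$ to the other sites has norm at most $2\eps\leq1$. The block inversion formula thus gives $\|G_I\|\leq M_j+(1+M_j)^2\cdot2/\delta_j\leq M_{j+1}$.
\end{proof}

\begin{claim}\label{claim:compare}
Let $F$ and $F'$ be frames at the same point $\theta$, each of level $j$ or $j+1$. If $(\cH1)$ holds at their levels, then $|\Sigma_F(\theta)-\Sigma_{F'}(\theta)|\leq2\eta_j$.
\end{claim}
\begin{proof}
Let $I=(0,b)$ and $I'=(0,b')$ be the right halves of the two frames. We may assume $b<b'$. Block inversion gives
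\[
\eps^2G_{I'}(1,1)-\eps^2G_I(1,1)=\tau(I)^2\,G_{I'}(b,b),
\]
which is also true for empty $I$. Since $b\geq r_j$, \eqref{eq:tau} shows that the modulus of the right-hand side is at most $M_{j+1}^3e^{-2\gamma r_j}\leq\eta_j$. The left halves are treated in the same way.
\end{proof}

\begin{claim}\label{claim:correct}
Let $j\geq1$ and assume $(\cH1)_{j-1}$, $(\cH1)_j$ and $(\cH3)_{j-1}$. Then there is a smooth function $w_j$, supported in $\cC_j$ and with $|w_j|\leq4\eta_{j-1}$, such that $v_j=v_{j-1}+w_j$ satisfies $(\cH2)_j$ and $(\cH3)_j$.
\end{claim}
\begin{proof}
Let $P$ be a maximal $\varrho_{j+1}$-separated subset of $K$. The arcs $B(p,2\varrho_{j+1})$, $p\in P$, cover $\cC_{j+1}$, and each point lies in at most seven of the arcs $B_p=B(p,3\varrho_{j+1})\subseteq\cC_j$. Choose smooth functions $\chi_p\geq0$ supported in $B_p$ such that $\sum_p\chi_p\leq1$, with equality on $\cC_{j+1}$, and such that their $s$-th derivatives are bounded by $C_s\varrho_{j+1}^{-s}$.

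For $p\in P$, let $a_p<0<b_p$ be the times of the previous and the next visit of $p$ to $\{d<2\varrho_j\}$. The intervals $(a_p,0)$ and $(0,b_p)$ form a $j$-frame at \emph{every} $\theta\in B_p$. Indeed, their lengths are at least $R_j$. At their sites, we have $d(\theta_n)\geq2\varrho_j-3\varrho_{j+1}\geq\varrho_j$, which is (R1). Finally, $\theta_{a_p}$, $\theta$ and $\theta_{b_p}$ lie in $\cC_{j-1}$, which gives (R2). The shift $\Sigma_p$ of this frame is a smooth function on $B_p$. We define
\begin{equation}\label{eq:w}
w_j=\sum_{p\in P}\chi_p\cdot(g+\Sigma_p-v_{j-1}).
\end{equation}

Let $\theta\in\cC_j$ and let $F$ be any $j$-frame at $\theta$. Comparing $F$ with a $(j-1)$-frame at $\theta$, we obtain from $(\cH3)_{j-1}$ and Claim~\ref{claim:compare} that
\begin{equation}\label{eq:res}
|v_{j-1}(\theta)-g(\theta)-\Sigma_F(\theta)|\leq4\eta_{j-1}.
\end{equation}
This gives $|w_j|\leq4\eta_{j-1}$, and then $(\cH2)_j$. On $\cC_{j+1}$, the function $v_j-g=\sum_p\chi_p\Sigma_p$ is a convex combination of shifts of $j$-frames. Hence, $(\cH3)_j$ follows from Claim~\ref{claim:compare}.
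\end{proof}

Claims~\ref{claim:schur} and~\ref{claim:correct} complete the induction.

\begin{claim}\label{claim:smooth}
The functions $v_j$ converge in $C^\infty$.
\end{claim}
\begin{proof}
Uniform convergence is clear. Fix $s\geq1$. In this proof, $C$ may depend on $s$ and $g$, but not on $j$. Put
\[
X_j=\max\big\{1,\ \max_{1\leq i\leq2s}\|\partial_\theta^iv_j\|_\infty^{1/i}\big\}.
\]
Let $1\leq i\leq2s$. The $i$-th derivative of $G_I=H_I^{-1}$ is a sum of at most $C$ terms
\[
\pm G_I(\partial_\theta^{i_1}H_I)G_I\cdots(\partial_\theta^{i_k}H_I)G_I,\qquad i_1+\dots+i_k=i,\quad i_1,\dots,i_k\geq1.
\]
On $B_p$, we therefore have $|\partial_\theta^i\Sigma_p|\leq CM_j^{i+1}X_{j-1}^i\leq C(M_j^2X_{j-1})^i$. By \eqref{eq:res}, the undifferentiated brackets in \eqref{eq:w} have modulus at most $1$. Leibniz' rule and \eqref{eq:M} give
\[
\|\partial_\theta^iw_j\|_\infty\leq C(M_j^2X_{j-1}/\varrho_{j+1})^i\leq C(M_{j+1}X_{j-1})^i.
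\]
Thus, $X_j\leq CM_{j+1}X_{j-1}$, and \eqref{eq:M} yields $X_j\leq C^{j+1}M_{j+2}$. By the Landau--Kolmogorov inequality,
\[
\|\partial_\theta^sw_j\|_\infty^2\leq C\|w_j\|_\infty\|\partial_\theta^{2s}w_j\|_\infty\leq CM_j^3\,(C^{j+1}M_{j+2})^{2s}\,e^{-\gamma r_{j-1}}.
\]
Recall that $r_{j-1}/\log M_{j+2}\to\infty$ and $\log M_{j+2}\geq j$. For large $j$, the right-hand side is hence at most $e^{-j}$, so that $\sum_j\|\partial_\theta^sw_j\|_\infty<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:realisation}]
Put $v=\lim_jv_j$, $V=v/\eps$, and $A=A^V$. The matrix $A_n(\theta)$ maps $(y_0,y_{-1})$ to $(y_n,y_{n-1})$ for every solution of
\[
\eps(y_{n+1}+y_{n-1})=v(\theta_n)y_n.
\]
Let $y^a$ be the solution with $y^a_a=0$ and $y^a_{a+1}=1$. Since $v=v_{j-1}$ outside $\cC_j$, we have $y^a_b=\eps^{a+1-b}\det H_{(a,b)}$ whenever $(a,b)$ is $j$-regular. Consider
\[
\Lambda=\{\theta\colon\theta_n\notin\cC_i\text{ for all }i\text{ and all }0<|n|<r_i\}.
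\]
By \eqref{eq:r}, we have $|\Lambda|\geq1/2$.

Suppose $a<b$ and $\theta_a,\theta_b\in\Lambda$. Let $j$ be minimal with $r_j>b-a$. Then $(a,b)$ is $j$-regular. Since $r_{j-1}\leq b-a$, we have $\log M_j=o(b-a)$ as $b-a\to\infty$. Thus, $(\cH1)_j$ and \eqref{eq:tau} give
\begin{equation}\label{eq:growth}
\sgn y^a_b=\prod_{a<n<b}\varphi(\theta_n)\qquad\text{and}\qquad|y^a_b|\geq e^{(\gamma-o(1))(b-a)}.
\end{equation}
Almost every orbit visits $\Lambda$ infinitely often in both time directions. Therefore, $L(A)\geq\gamma>0$.

For typical $\theta\in\Lambda$, let $y$ be the solution with $(y_0,y_{-1})=u(\theta)$. Then $y_a\to0$ as $a\to-\infty$. Choose a solution $z$ with $y_{n+1}z_n-y_nz_{n+1}=1$, so that
\[
y^a_n=y_nz_a-z_ny_a.
\]
Fix $n\geq0$ with $\theta_n\in\Lambda$, and let $a\to-\infty$ along visits to $\Lambda$. We have $|y^a_n|\to\infty$ and $z_ny_a\to0$. Hence, $y_n\neq0$, and eventually $\sgn y^a_n=\sgn(y_nz_a)$. Applying this to $n$ and to $0$, we get from \eqref{eq:growth} that
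\[
\sgn(y_n/y_0)=\varphi^{(n)}(\theta).
\]
On $\Lambda$, we choose the sign of $u$ such that its first coordinate is positive. Then $\sigma^{(n)}(\theta)=\varphi^{(n)}(\theta)$ whenever $\theta$ and $\theta_n$ lie in $\Lambda$. If $\theta\in\Lambda$ and $k>0$ is smaller than the first return time of $\theta$, we choose
\[
u(\theta_k)=\varphi^{(k)}(\theta)\,A_k(\theta)u(\theta)/|A_k(\theta)u(\theta)|.
\]
With this choice, $\sigma=\varphi$ almost everywhere.
\end{proof}

\subsection{A non-resonant set with many small gaps}
From now on, $\alpha$ is a Brjuno number. A \emph{gap} of a closed set $K$ is a component of $\T\setminus K$. We need a non-resonant set with the property that most orbits soon fall into a very small gap.

\begin{lem}\label{lem:K}
There is a countable non-resonant set $K$ such that the sets
\[
\Omega_l=\{\theta\colon\text{one of }\theta_0,\dots,\theta_{q_l-1}\text{ lies in a gap of length at most }2q_{l+1}^{-3}\}
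\]
satisfy $\sum_l|\T\setminus\Omega_l|<\infty$.
\end{lem}
\begin{proof}
For $q_{j-1}\leq|m|<q_j$, put $Q(m)=q_j$. There are at most $2q_j$ such integers $m$. Define
\begin{align*}
\cD&=\{c\colon\|c-m\alpha\|\geq Q(m)^{-3}\text{ for all }m\neq0\},\\
\mathcal F(c)&=\{c'\colon\|c'-c-m\alpha\|<Q(m)^{-13}\text{ for some }m\neq0\}.
\end{align*}
The relation $c'\in\mathcal F(c)$ is symmetric. By \eqref{eq:cf}, we have $c\notin\mathcal F(c)$. Further, $\cD\cap\mathcal F(0)=\emptyset$.

Divide $J_l=[0,\ell_l]$ into $q_{l+1}^6$ cells of equal length. For $l=1,2,\dots$, we go through the cells of $J_l$ one after another. In each cell, we select a point of $\cD$ which lies outside $\mathcal F(c)$ for all previously selected points $c$. If there is no such point, we call the cell \emph{empty}. Let $K_l$ be the set of points selected at stage $l$, and put $K=\{0\}\cup\bigcup_lK_l$.

The set $K$ can only accumulate at $0$ and is thus closed. By construction, $\Delta_K(n)\geq Q(n)^{-13}$. Since
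\[
\sum_nn^{-2}\log Q(n)\leq2\sum_{j\geq1}q_{j-1}^{-1}\log q_j<\infty,
\]
the set $K$ is non-resonant.

\begin{claim}
The empty cells of $J_l$ have total length at most $Cq_l^{-2}$.
\end{claim}
\begin{proof}[Proof of the claim]
The empty cells are covered by $J_l\setminus\cD$ and by the sets $J_l\cap\cD\cap\mathcal F(c)$ with $c\in K_i$, $i\leq l$. In the following, $Q(m)=q_j$.

Since $\|m\alpha\|>1/(2q_j)$ and $q_j\geq2$, the arc $B(m\alpha,q_j^{-3})$ can only meet $J_l$ if $\ell_l>1/(4q_j)$. This forces $q_j>q_l/4$. Thus,
\[
|J_l\setminus\cD|\leq\sum_{q_j>q_l/4}2q_j\cdot2q_j^{-3}\leq Cq_l^{-2}.
\]

Now consider the arc $B(c+m\alpha,q_j^{-13})$, where $c\in K_i$ and $i\leq l$. First, suppose $j\leq i$. The endpoint $\ell_j$ of $J_j$ is one of the points $\pm q_{j-1}\alpha$, so that $J_j\cap\cD\subseteq[0,\ell_j-q_j^{-3}]$. This interval contains $c$ as well as every $c'\in J_l\cap\cD$. By \eqref{eq:cf}, we get $\|c'-c-m\alpha\|\geq q_j^{-3}$. Hence, the arc does not meet $J_l\cap\cD$.

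Second, suppose $j>i$. As $c\in\cD$, we have $\|c+m\alpha\|\geq q_j^{-3}$. The arc can therefore only meet $J_l$ if $\ell_l\geq q_j^{-3}/2$, which forces $q_j^3\geq q_l/2$. The set $\bigcup_{i<j}K_i$ has at most $4q_j^6$ points. Altogether, these arcs contribute at most
\[
\sum_{q_j^3\geq q_l/2}4q_j^6\cdot2q_j\cdot2q_j^{-13}\leq Cq_l^{-2}.\qedhere
\]
\end{proof}

Let $Y_l$ be the set of points of $J_l$ which do not lie in a gap of length at most $2q_{l+1}^{-6}$. If a cell and both its neighbours are non-empty, then the cell meets $Y_l$ only in points of $K$. The claim hence gives $|Y_l|\leq Cq_l^{-2}$. To estimate $|\T\setminus\Omega_l|$ for $l\geq2$, we distinguish two cases.

Suppose $q_{l+1}\geq q_l^2$. By \eqref{eq:cf}, the arcs $J_l-n\alpha$ with $0\leq n<q_l$ have disjoint interiors and total length $1-q_{l-1}\ell_{l+1}\geq1-1/q_l$. Thus,
\[
|\T\setminus\Omega_l|\leq1/q_l+q_l|Y_l|\leq C/q_l.
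\]

Suppose $q_{l+1}<q_l^2$. The arcs $J_{l-1}-n\alpha$ with $0\leq n<q_{l-1}+q_{l-2}$ cover $\T$, and $q_{l-1}+q_{l-2}\leq q_l$. The points of $J_{l-1}\setminus Y_{l-1}$ lie in gaps of length at most $2q_l^{-6}\leq2q_{l+1}^{-3}$. Thus,
\[
|\T\setminus\Omega_l|\leq2q_{l-1}|Y_{l-1}|\leq C/q_{l-1}.
\]
In both cases, the bound is summable.
\end{proof}

\subsection{Occurrence of a Lebesgue component}
\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Take $K$ from Lemma~\ref{lem:K} and choose $l_0\geq2$ such that $\Omega=\bigcap_{l\geq l_0}\Omega_l$ has positive measure. We assign independent, uniformly distributed signs to the gaps of $K$. This defines a random locally constant function $\varphi\colon\T\setminus K\to\{\pm1\}$. Note that $\Omega$ does not depend on the signs.

Suppose the orbits of $\theta$ and $\theta'$ avoid $K$. The expectation $\mathbb E[\varphi^{(n)}(\theta)\varphi^{(n)}(\theta')]$ equals $1$ if every gap contains an even number of the $2n$ points $\theta_k,\theta'_k$ with $0\leq k<n$. Otherwise, it equals $0$.

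Let $\theta\in\Omega$ and $q_l\leq n<q_{l+1}$ with $l\geq l_0$. One of the points $\theta_0,\dots,\theta_{n-1}$ lies in a gap $I$ with $|I|\leq2q_{l+1}^{-3}<\ell_{l+1}$. By \eqref{eq:cf}, none of the others does. The above expectation therefore vanishes unless $\theta'_k\in I$ for some $0\leq k<n$. The set of such $\theta'$ has measure at most $n|I|\leq2n^{-2}$. With $h=\mathbf 1_\Omega$, Fubini's theorem gives
\[
\mathbb E\,|\langle U_\varphi^nh,h\rangle|^2\leq\int_\Omega\int_\T\mathbb E[\varphi^{(n)}(\theta)\varphi^{(n)}(\theta')]\,d\theta'\,d\theta\leq2n^{-2}\qquad(n\geq q_{l_0}).
\]
Hence, $\sum_n|\langle U_\varphi^nh,h\rangle|^2<\infty$ for almost every choice of the signs. Fix such a choice. The spectral measure of $h\neq0$ then has a density in $L^2$. By Lemma~\ref{lem:purity}, the operator $U_\varphi$ has Lebesgue spectrum.

Theorem~\ref{thm:realisation} provides $V\in C^\infty(\T,\R)$ such that $A=A^V$ has $L(A)>0$ and orientation cocycle $\varphi$. Since $U_\varphi$ has no eigenvectors, $\mu_A$ is an SNA. Its spectrum on the odd functions is that of $U_\varphi$, which proves the theorem.
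\end{proof}

\end{document}
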